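\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,a4wide}
\numberwithin{equation}{section}

\def\Z{\mathbf{Z}}
\def\Q{\mathbf{Q}}
\def\C{\mathbf{C}}
\def\T{\mathbf{T}}
\def\I{\mathbf{I}}
\def\J{\mathbf{J}}
\def\OL{\mathcal{O}}
\def\HH{\mathcal{H}}
\def\NN{\mathcal{N}}
\def\FF{\mathcal{F}}
\def\LL{\mathcal{L}}
\def\XX{\mathfrak{X}}
\def\m{\mathfrak{m}}
\def\n{\mathfrak{n}}
\def\p{\mathfrak{p}}
\def\q{\mathfrak{q}}
\def\Qbar{\overline{\Q}}
\def\GL{\mathrm{GL}}
\def\PGL{\mathrm{PGL}}
\def\Gal{\mathrm{Gal}}
\def\Nm{\mathrm{N}}
\def\Ig{\mathrm{Ig}}
\def\Frob{\mathrm{Frob}}
\def\ord{\mathrm{ord}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Frac}{Frac}

\newtheorem{theorem}{Theorem}[section]
\newtheorem*{theorem*}{Main Theorem}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
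\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title[Finiteness of non-CM forms of partial weight one]{Only finitely many non-CM Hilbert modular forms of partial weight one occur in a $\p$-adic tower}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Fix a real quadratic field, an odd integer $k\ge 3$, a split prime $\p$ above $p\geq 5$, and a level $\n$ and nebentypus prime to $p$. We prove that only finitely many newforms of weight $[k,1]$ and level $\n\p^n$, for all $n$ together, fail to have complex multiplication. No ordinarity is assumed.
\end{abstract}

\maketitle

\section{Introduction}

How common are Hilbert modular forms of partial weight one without complex multiplication (CM)? Moy and Specter \cite{MS} showed that they exist, by finding a conjugate pair of weight $[5,1]$ and level $14$ over $\Q(\sqrt5)$. Their search also suggests that such forms are very rare, since it produced no others.

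In parallel weight one, the corresponding rarity is easy to explain. The Galois representation of a non-dihedral newform has projective image $A_4$, $S_4$ or $A_5$. By the theorem of Hermite and Minkowski, only finitely many twist classes are unramified outside a given finite set of primes. In partial weight one the Galois images are infinite, and no substitute for this argument is at hand: in general the forms are not known to be motivic, the Ramanujan conjecture is open, and there is no dimension formula.

This note proves a finiteness theorem of Hermite type in partial weight one, in which the ramification at one split prime $\p$ is unrestricted (see Theorem~\ref{theorem:finite}). We know of no earlier theorem of this kind. As in \cite{MS}, we work over a real quadratic field.

\subsection{The Method}
The closest earlier work concerns Hida families. Ghate and Vatsal \cite{GV} proved that a Hida family with infinitely many classical members of weight one has CM, and this was extended to Hilbert forms of parallel weight one in \cite{BGV}. Both proofs use the finiteness of the Galois images. Stubley \cite{St} gave a proof over $\Q$ which avoids it, and proposed it as a route to ordinary families in partial weight one. We borrow two ideas from him. The first is that in weight one, ordinarity is preserved by Galois conjugation, so Hida theory bounds the number of conjugates of a form over its character field. The second is that sums of Hecke eigenvalues over these conjugates are short sums of roots of unity, which forces the power series interpolating them to be \emph{exponential polynomials} $\sum_e c_e(1+T)^e$. Stubley then concludes by quoting Hida's characterization of ordinary CM families by their Hecke fields (cf.\ \cite{H3}).

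\medskip
The forms in a tower of levels need not be ordinary at either prime above $p$, and three further steps are needed to treat all of them. First, we approximate a form of weight $[k,1]$ by forms of regular weights $[k,j]$, without changing $k$ or the level at the other prime above $p$. This rests on a vanishing theorem for the Hilbert modular surface in characteristic $p$. Second, we place the forms which are supercuspidal at $\p$ in families that are finite over an Iwasawa algebra. Hida theory is replaced here by the $p$-adic Langlands correspondence, through the work of Colmez, Pa\v{s}k\=unas and Pan. (Locally induced deformations were used for a different finiteness problem by Calegari and Talebizadeh Sardari \cite{CS}.)

\medskip
Third, we need a criterion for CM that applies to these non-ordinary families. The number of terms in the exponential polynomial attached to a prime $\q$ is at first bounded only by a power of $\Nm\q$. We show that the terms correspond to Weil numbers in a single number field, so that their number is bounded independently of $\q$. A Hankel determinant of traces then vanishes on the whole Galois group, and this is incompatible with Zariski dense image.

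\begin{theorem*}
Let $F$ be a real quadratic field and $k\ge3$ an odd integer. Let $p\ge5$ be a prime which splits in $F$, and let $\p$ be a prime of $F$ above $p$. Let $\n$ be an ideal prime to $p$, and $\chi$ a totally odd ray class character of conductor dividing $\n\infty_1\infty_2$. Then
$$\bigcup_{n\ge0}S_{[k,1]}(\Gamma_0(\n\p^n),\chi,\C)$$
contains only finitely many newforms without complex multiplication.
\end{theorem*}

\begin{remark}
The CM forms must be excluded. If there is one, then multiplying its Gr\"ossencharacter by ring class characters of $\p$-power conductor gives infinitely many. The weight one is also essential, since in regular weight the number of non-CM newforms of level $\n\p^n$ grows like $p^n$.

A form which is Steinberg at some prime does not have CM. So if $\chi$ is the character of conductor $(7)\infty_1\infty_2$ in \cite{MS} and $\p$ is any split prime of $\Q(\sqrt5)$, then the new subspace of $S_{[5,1]}(\Gamma_0(14\p^n),\chi,\C)$, which has dimension two for $n=0$, vanishes for all large $n$.
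\end{remark}

\section{Hilbert Modular Forms}

Fix $F,k,p,\p,\n$ as in the Main Theorem, and write $p\OL_F=\p\p'$. We identify $\C$ with $\Qbar_p$ so that the second real embedding of $F$, which carries the weight one, induces $\p$. The letter $\q$ always denotes a prime of $F$ not dividing $\n p$. Frobenius elements are geometric and correspond to uniformizers, and $G_\p\subset G_F$ is a decomposition group at $\p$. The \emph{house} of an algebraic number is the largest absolute value of its complex conjugates over $\Q$.

Let $\OL$ be the ring of integers of a sufficiently large finite extension of $\Q_p$, let $\kappa$ be its residue field, and put $\Lambda=\OL[[T]]$. A \emph{point} of a topological $\OL$-algebra is a continuous $\OL$-algebra map to $\Qbar_p$. A point of a $\Lambda$-algebra \emph{lies above} $t$ if it sends $1+T$ to $t$.

\subsection{Newforms and CM Forms}\label{sect:newforms}
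We let $\chi$ run over all the totally odd characters of conductor dividing $\n\infty_1\infty_2$. For $r\ge0$, let $\NN_r$ be the set of unitary cuspidal representations $\pi$ of weight $[k,2r+1]$ whose level divides some $\n\p^n$ and whose central character is one of these $\chi$. The Main Theorem is a statement about $\NN_0$.

Let $a_\q(\pi)$ be the trace of the Satake parameter of $\pi_\q$, and put
$$\lambda_\q(\pi)=a_\q(\pi)^2\chi(\q)^{-1}-1=|a_\q(\pi)|^2-1 .$$
Shimura \cite[\S2]{Sh} proved that the classically normalized Hecke eigenvalues are algebraic integers, and that the Galois conjugates of a newform are newforms. Our weights are odd, so the two normalizations differ by an integer power of $\Nm\q$. Hence $\Gal(\Qbar/F)$ acts on $\NN_r$, with $a_\q(\sigma\pi)=\sigma a_\q(\pi)$. The Langlands parameter of $(\sigma\pi)_\p$ is likewise the $\sigma$-conjugate of that of $\pi_\p$ \cite[\S35]{BH}. Together with the trivial bound for unitary representations, this gives, for $\pi\in\NN_r$,
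\begin{equation}\label{eq:bounds}
\lambda_\q(\pi)\text{ is totally real of house}\le3\Nm\q,\qquad (\Nm\q)^{k+2r}\lambda_\q(\pi)\text{ is an algebraic integer.}
\end{equation}

We say that $\pi$ has CM by a totally odd quadratic character $\epsilon$ if $\pi\cong\pi\otimes\epsilon$. Such an $\epsilon$ is unramified outside $\n p\infty$, so it lies in a finite set. For $\epsilon$ in this set, the condition is equivalent to
\begin{equation}\label{eq:cm}
\lambda_\q(\pi)=-1\quad\text{whenever }\epsilon(\q)=-1.
\end{equation}

Attached to $\pi\in\NN_r$ is a semisimple representation $\rho_\pi:G_F\to\GL_2(\Qbar_p)$ with $\tr\rho_\pi(\Frob_\q)=a_\q(\pi)$ and determinant $\chi$ \cite{T,J}. The trace of $\Frob_\q$ on the three-dimensional adjoint representation $\ad\rho_\pi$ is $\lambda_\q(\pi)$. If $r\ge1$, then $\rho_\pi$ is irreducible, and $\rho_\pi|_{G_\p}$ is de Rham with Hodge--Tate weights $\pm r$ \cite{T,Sk}. In that case the image of $\rho_\pi$ in $\PGL_2$ is infinite, and so it is Zariski dense unless $\pi$ has CM.

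\subsection{Fourier Expansions and Hecke Operators}\label{sect:hecke}
In Sections \ref{sect:hecke}--\ref{sect:completed} we fix $\chi$. For $n\ge1$ put
$$K_n=\left\{\begin{pmatrix}a&b\\c&d\end{pmatrix}\in\GL_2(\Z_p):\ c\equiv0,\ a\equiv d \pmod{p^n}\right\}.$$
Let $S_r$ be the space of adelic holomorphic cusp forms of weight $[k,2r+1]$ and central character $\chi$ which have the usual level $K_1(\n)$ away from $\p$, and level $K_n$ at $\p$ for some $n$.

For $f\in S_r$, let $W_f(y)$ be the value of its finite Whittaker function at $\mathrm{diag}(y,1)$. It is supported on the set $Y$ of finite ideles $y$ for which $y\mathfrak d$ is integral, where $\mathfrak d$ is the different. The $p$-adic Fourier expansion of $f$ is
\begin{equation}\label{eq:expansion}
A_f(y)=W_f(y)\,|y|^{-1/2}\,y_{\p'}^{(k-1)/2}\,y_\p^{\,r}.
\end{equation}
For fixed $y$ and totally positive $\xi\in F$, the numbers $A_f(\xi y)$ are, up to a common factor, the classical Fourier coefficients of the component of $f$ indexed by $y$. The function $A_f$ is $p$-adically bounded.

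Let $T_\q$ be the Hecke operator with eigenvalues $a_\q(\pi)$. At $\p$, define operators on $S_r$ by
$$U=p^{r-1/2}\sum_{b=0}^{p-1}\begin{pmatrix}p&b\\0&1\end{pmatrix},\qquad \langle a\rangle=a^r\begin{pmatrix}a&0\\0&1\end{pmatrix}\quad(a\in\Z_p^\times).$$
Let $\varpi_\q$ be a uniformizer at $\q$, and regard $p$ and $a$ as ideles at $\p$. For $y\in Y$ we have
\begin{equation}\label{eq:hecke}
A_{T_\q f}(y)=A_f(y\varpi_\q)+\chi(\q)A_f(y/\varpi_\q),\qquad A_{Uf}(y)=A_f(yp),\qquad A_{\langle a\rangle f}(y)=A_f(ya).
\end{equation}
These formulas do not depend on $r$, and they do not increase the supremum norm.

Put $\HH=\OL[T_\q]$ and $\HH^+=\HH[U,\langle a\rangle]$. The image of either ring in the endomorphisms of a finite-dimensional stable subspace of $\bigoplus_{r\ge1}S_r$ is a finite $\OL$-algebra. Let $\T_\chi$ and $\T^+_\chi$ be the inverse limits of these images. Let $\T_\chi^{\ord}$ be the factor of $\T_\chi^+$ on which $U$ is invertible. It is a $\Lambda$-algebra through $1+T\mapsto\langle1+p\rangle$.

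\subsection{Approximation by Forms of Regular Weight}\label{sect:approx}
The usual congruences to regular weight raise both weights at once. We need to raise only the second.

Let $K'\subset K_1(\n)$ be a sufficiently small open normal subgroup which is maximal at $p$. Let $X$ be a smooth projective toroidal compactification over $\OL$ of the Hilbert modular surface of level $K'$, with boundary $\partial$ (see \cite{R} and \cite[\S2]{TX}). It is defined over an unramified extension of $\Z_p$, and its geometric components are components of Rapoport's compactified moduli space, which carries the Hodge line bundles $\omega_1,\omega_2$. Let $\FF$ be the line bundle of cusp forms of weight $[k,1]$, and let $\LL$ be the summand of $\Omega^1_X(\log\partial)$ belonging to the second embedding. On each geometric component,
$$\FF\cong\omega_1^k\omega_2(-\partial),\qquad\LL\cong\omega_2^2,\qquad\Omega^2_X\cong\omega_1^2\omega_2^2(-\partial).$$
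The sections of $\FF\otimes\LL^r$ are the cusp forms of weight $[k,2r+1]$ and level $K'$.

\begin{lemma}\label{lemma:vanishing}
For $r\ge1$ we have $H^1(X_\kappa,\FF\otimes\LL^r)=0$.
\end{lemma}

\begin{proof}
We work on a geometric component of $X_\kappa$. Since $p$ splits, the $i$-th partial Hasse invariant is a section of $\omega_i^{p-1}$. Its zero locus does not meet $\partial$. On that locus, Verschiebung induces an isomorphism $\omega_i^{-1}\cong\omega_i^p$. So $\omega_i$ has degree zero on the curves inside the zero locus, and nonnegative degree on all other curves. Thus $\omega_1$ and $\omega_2$ are nef. Their product is big, being the pullback of an ample bundle on the minimal compactification.

It follows that $\mathcal M=\omega_1^{k-2}\omega_2^{2r-1}$ is nef and big. On a smooth projective surface which lifts modulo $p^2$, every nef and big $\mathcal M$ satisfies $H^1(\mathcal M^{-1})=0$ \cite[Corollaire 2.8]{DI}. Since $\FF\otimes\LL^r\cong\Omega^2_X\otimes\mathcal M$, Serre duality gives the lemma.
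\end{proof}

The next proof adapts the density argument of Katz and Hida \cite{H2}. Our ordinary locus is not affine, and Lemma~\ref{lemma:vanishing} takes the place of affineness.

\begin{prop}\label{prop:approx}
If $f\in S_0$ is an eigenvector for $\HH$ (respectively $\HH^+$), then its eigenvalues define a point of $\T_\chi$ (respectively $\T_\chi^+$).
\end{prop}

\begin{proof}
It suffices to show that $A_f$ is a uniform limit of functions $A_g$ with $g\in\bigoplus_{r\ge1}S_r$. Indeed, suppose that $\|A_f\|=1$ and $\|A_f-A_g\|\le p^{-m}$, and let $W$ be a finite-dimensional stable subspace containing $g$. If a Hecke operator acts on $W$ as $p^m$ times another Hecke operator, then by \eqref{eq:hecke} its eigenvalue on $f$ has absolute value at most $p^{-m}$. This is the required continuity.

In proving the approximation we may enlarge $\OL$. Write $X_m$ for $X$ modulo $p^m$. Let $\XX$ be the open part of the $p$-adic completion of $X$, containing $\partial$, on which the $\p$-divisible group of the universal abelian surface is ordinary. No condition is imposed at $\p'$. Let $\mathbb L$ be the tensor product of the Tate modules of the \'etale part of this group and of the Cartier dual of its connected part. It is a $\Z_p$-local system of rank one on $\XX$, and the Kodaira--Spencer map identifies $\mathbb L\otimes\OL_\XX$ with $\LL$. Let $\Ig\to\XX$ be the $\Z_p^\times$-torsor of generators of $\mathbb L$, let $\tau$ be the tautological generator, and put $V=\varprojlim_mH^0(\Ig_m,\FF)$. We use three standard properties of the Igusa tower (cf.\ \cite[Chapter I]{K}, \cite[Chapter 4]{H2}).
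\begin{enumerate}
\item Division by $\tau^r$ embeds $H^0(\XX,\FF\otimes\LL^r)$ in $V$. A generator of $\mathbb L/p^n$ and a primitive $p^n$-th root of unity determine a $K_n$-level structure on the generic fibre. So $f$ also defines an element of $V[1/p]$.
\item Fourier expansion is a bounded map from $V[1/p]$ to the bounded functions on $Y$. On classical forms it is given by \eqref{eq:expansion}. The factor $y_\p^r$ there compares $\tau^r$ with the usual generator of $\LL^r$ at the cusp.
\item The reduction of $\tau^{p-1}$ extends to a section $h$ of $\LL^{p-1}$ on $X_\kappa$, the square of the partial Hasse invariant at $\p$. Its nonvanishing locus is $\XX_\kappa$.
\end{enumerate}

Let $V'\subset V[1/p]$ be the closure of the span of the spaces $H^0(X,\FF\otimes\LL^r)[1/p]$ with $r\ge1$. We claim that $V'=V[1/p]$.

Given $m$, a sufficiently high power $h^{p^a}$ lifts canonically to $X_m$. The lift equals $\tau^w$ on $\XX_m$, where $w=(p-1)p^a$. For $r\ge0$, multiplication by this lift gives
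$$H^i(\XX_m,\FF\otimes\LL^r)=\varinjlim_sH^i(X_m,\FF\otimes\LL^{r+sw}).$$
By Lemma~\ref{lemma:vanishing}, this vanishes for $i=1$. The lemma also shows that for $i=0$ and $s\geq1$, the sections on the right lift to $X$. Hence $H^0(\XX,\FF\otimes\LL^r)\subset V'$ for every $r\ge0$.

Let $P_d$ be the module of polynomials over $\Q_p$ of degree at most $d$ which map $\Z_p^\times$ into $\Z_p$. Twisting $P_d$ by the torsor $\Ig$ gives a vector bundle $\mathcal P_d$ on $\XX$. The degree filters it with graded pieces $\LL^0,\dots,\LL^d$, and the filtration splits after inverting $p$. By Mahler's theorem, the space of continuous functions $\Z_p^\times\to\Z/p^m$ is the union of the $P_d/p^m$. So any $v\in V$ is, modulo $p^m$, a section of $\FF\otimes\mathcal P_d$ on $\XX_m$ for some $d$. By the vanishing of $H^1$, this section lifts to an element of
$$H^0(\XX,\FF\otimes\mathcal P_d)\subset\bigoplus_{r=0}^dH^0(\XX,\FF\otimes\LL^r)[1/p]\subset V'.$$
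This proves the claim.

Finally, the projector onto the forms of level $K_1(\n)$ and central character $\chi$ is a linear combination, independent of $r$, of finitely many prime-to-$p$ translations. It is bounded on $V[1/p]$ and fixes $f$. We apply it to classical approximations of $f$, and use (2).
\end{proof}

\subsection{Completed Cohomology}\label{sect:completed}
Let $B$ be the quaternion algebra over $F$ ramified exactly at the two real places, and let $\varepsilon$ be the $p$-adic cyclotomic character. Let $\widetilde\Pi$ be the Banach space of continuous $\OL[1/p]$-valued functions on $B^\times\backslash(B\otimes\mathbb A^\infty_F)^\times$ with level $K_1(\n)$ away from $p$ and central character $\chi\varepsilon$. Put
$$\Pi=\bigl(\widetilde\Pi\otimes(\Sym^{k-2}\otimes\det{}^{(3-k)/2})^\vee\bigr)^{\GL_2(\OL_{\p'})}.$$
This is an admissible unitary representation of $\GL_2(F_\p)=\GL_2(\Q_p)$, whose locally algebraic vectors are dense. By the Jacquet--Langlands correspondence, they form the sum, over $r\ge1$ and $\pi\in\NN_r$ with central character $\chi$, of nonzero finite multiples of
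$$\pi_\p\otimes|\det|^{1/2}\otimes\Sym^{2r-1}\otimes\det{}^{1-r}.$$
So $\T_\chi$ is the Hecke algebra of $\Pi$, and is a quotient of that of $\widetilde\Pi$. In particular it is a finite product of complete noetherian local rings, and it carries a two-dimensional pseudocharacter of $G_F$ sending $\Frob_\q$ to $T_\q$ \cite[\S3.3]{Pan}. We write $\rho_z$ for the semisimple representation at a point $z$.

Taking highest weight vectors embeds $S_r$, for $r\ge1$, in the invariants of $\Pi\otimes\Qbar_p$ under $\left(\begin{smallmatrix}1&\Z_p\\0&1\end{smallmatrix}\right)$, compatibly with $\HH^+$. Hida's control theorem for the ordinary part of these invariants takes the following form.

\begin{prop}[Hida \cite{H1}]\label{prop:hida}
The ring $\T^{\ord}_\chi$ is finite over $\Lambda$. If $r\ge1$ and $\zeta\in\mu_{p^\infty}$, then every point above $\zeta(1+p)^r$ comes from an element of $\NN_r$.
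\end{prop}

This is usually stated with the ordinary condition at every prime above $p$. For a definite quaternion algebra the proof takes place one prime at a time. It uses that $U$ lowers the $\Gamma_0(\p^n)$-level, and that $U$ is nilpotent modulo $p^m$ on the kernel of the projection of $\Sym^{2r-1}$ to an extreme weight. Neither fact involves the fixed coefficients at $\p'$.

For a maximal ideal $\m$ of $\T_\chi$, let $R_\m$ be the universal deformation ring, with determinant $\chi$, of the residual pseudocharacter restricted to $G_\p$.

\begin{prop}\label{prop:pan}
The natural map $R_\m\to\T_{\chi,\m}$ is finite. Let $z$ be a point of $\T_\chi$ such that $\rho_z|_{G_\p}$ is irreducible and de Rham with Hodge--Tate weights $\pm r$, where $r\ge1$. Then $z$ comes from an element of $\NN_r$.
\end{prop}

\begin{proof}
We follow Pan's argument for $\widetilde\Pi$, and use the following results.
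\begin{enumerate}
\item The residual pseudocharacter determines a block in the category of duals of locally admissible smooth representations of $\GL_2(\Q_p)$ on torsion $\OL$-modules with the given central character. The ring $R_\m$ maps to the centre of this block, and the endomorphism ring of the projective generator $P$ of the block is finite over $R_\m$ (\cite{Pa}; \cite[Theorems 1.2 and 1.3]{PT}).
\item The dual of the unit ball of $\widetilde\Pi_\m$ lies in this block. The action of $R_\m$ on it through the centre agrees with the action through the Hecke algebra \cite[\S3.5]{Pan}.
\item Suppose $R_\m$ acts on a nonzero admissible unitary Banach representation in the block through the trace of an absolutely irreducible $\rho$. Then that representation contains the one attached to $\rho$ by the $p$-adic Langlands correspondence \cite{Pa}. The latter has nonzero locally algebraic vectors if $\rho$ is de Rham with distinct Hodge--Tate weights \cite{Co}.
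\end{enumerate}
Let $M$ be the dual of the unit ball of $\Pi_\m$. Since $\Pi_\m$ is a closed subrepresentation of a finite sum of copies of $\widetilde\Pi_\m$, statement (2) holds for $M$ too. By admissibility, $\mathrm{Hom}(P,M)$ is finitely generated over $\mathrm{End}(P)$, and hence over $R_\m$. It is a faithful $\T_{\chi,\m}$-module, so $\T_{\chi,\m}$ is finite over $R_\m$.

Every point $z$ of $\T_{\chi,\m}$ lies in the support of this module, so the eigenspace $\Pi[z]$ is nonzero after extending scalars. Under the hypothesis on $z$, it contains a nonzero locally algebraic vector by (3). Thus $z$ comes from $\NN_{r'}$ for some $r'\ge1$, and the Hodge--Tate weights give $r'=r$.
\end{proof}

\subsection{The Families}\label{sect:families}
Let $\pi\in\NN_0$. If $\pi_\p$ is a twist of the Steinberg representation, then its conductor divides $\p^2$, because $p$ is odd and $\chi_\p$ is unramified. Otherwise $\pi_\p$ is either a principal series or a supercuspidal whose parameter is $\Ind\theta$, for a character $\theta$ of one of the three quadratic extensions $E/\Q_p$. We call these the four \emph{types}. (They may overlap.) In the supercuspidal case $\theta|_{\Q_p^\times}=\chi_\p\omega_E$, where $\omega_E$ is the quadratic character of $E$. Since $E^\times/\Q_p^\times$ is compact, $\theta$ has finite order, and we regard it as a character of $G_E$.

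The following lemma is proved by the congruences of Wiles and Jarvis. For much more general statements, see \cite{BP}.

\begin{lemma}\label{lemma:local}
If $\pi\in\NN_0$ is supercuspidal at $\p$ with parameter $\Ind\theta$, then $\rho_\pi|_{G_\p}\cong\Ind\theta$.
\end{lemma}

\begin{proof}
Choose a totally real quadratic extension $F'/F$ with a prime $\mathfrak P$ above $\p$ such that $F'_{\mathfrak P}=E$. The base change of $\pi$ to $F'$ is cuspidal, and has weight one at both embeddings which induce $\mathfrak P$. Its component at $\mathfrak P$ is the principal series of $\theta$ and the conjugate character $\theta'\ne\theta$. Let $f$ be a form in it whose Kirillov function at $\mathfrak P$ is $\theta|\cdot|^{1/2}$ on $\OL_E\setminus\{0\}$ and zero elsewhere. Define $A_f$ over $F'$ as in \eqref{eq:expansion}, and scale it to have norm one. For nonzero $x\in\OL_E$, it is an eigenvector of the operator $U_x:A(y)\mapsto A(yx)$, with the unit eigenvalue $\theta(x)$.

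There is a form of parallel weight whose Fourier expansion is congruent to $1$ modulo $p$ \cite{W,J}. Multiply $f$ by a sufficiently divisible power of it, and apply the ordinary projector at $\mathfrak P$. We obtain a $\mathfrak P$-ordinary form $g$ of regular weight with $A_g\equiv A_f\pmod{p^m}$. So the eigenvalues of $f$ modulo $p^m$ define a character of the Hecke algebra generated by the $U_x$ and the unramified operators on the $\mathfrak P$-ordinary forms of that weight and level.

This algebra is reduced, since in regular weight the ordinary part of a local component has dimension at most one. Let $\Theta$ be the character of $G_E$ corresponding to $x\mapsto U_x$. By local-global compatibility in regular weight \cite{Sk}, the pseudocharacter of the algebra restricts to $\Theta+\chi\Theta^{-1}$ on $G_E$. Hence $\tr\rho_\pi|_{G_E}\equiv\theta+\theta'\pmod{p^m}$ for every $m$. As $\theta\ne\theta'$, the lemma follows.
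\end{proof}

Put $\T=\prod_\chi\T_\chi$, and let $\lambda_\q\in\T$ be the element $T_\q^2\chi(\q)^{-1}-1$. By Proposition~\ref{prop:approx} and strong multiplicity one, we may regard each $\NN_r$, including $\NN_0$, as a set of points of $\T$.

\begin{prop}\label{prop:family}
For each of the four types there are a finite $\Lambda$-algebra $\I$, a continuous map $\T\to\I$, and a principal unit $u\in\OL$ of infinite order, with the following properties.
\begin{enumerate}
\item[(a)] For each $\pi\in\NN_0$ of that type there is $t\in\mu_{p^\infty}$ such that every conjugate of $\pi$ under $\Gal(\Qbar/F(t))$ comes from a point of $\I$ above $t$. The conductor of $\pi$ is bounded in terms of the order of $t$.
\item[(b)] If $r\ge1$ and $\zeta\in\mu_{p^\infty}$, then every point of $\I$ above $\zeta u^r$ restricts to an element of $\NN_r$.
\end{enumerate}
\end{prop}

\begin{proof}
For the principal series type, take $\I=\prod_\chi\T_\chi^{\ord}$ and $u=1+p$. Finiteness and (b) are Proposition~\ref{prop:hida}. Suppose that $\pi_\p$ is the principal series of $\mu_1$ and $\mu_2$. The Kirillov function $\mu_i|\cdot|^{1/2}$ supported on $\Z_p\setminus\{0\}$ gives an $\HH^+$-eigenvector in $S_0$, on which $U=\mu_i(p)$ and $\langle a\rangle=\mu_i(a)$. By Proposition~\ref{prop:approx} it defines a point of $\T^+_\chi$, so $\mu_i(p)$ is integral for $i=1,2$. The product $\mu_1(p)\mu_2(p)$ is a root of unity, so both are units. Thus $\pi$ comes from a point of $\I$ above $t=\mu_1(1+p)$. The same argument applies to its conjugates over $F(t)$. Since $\mu_1\mu_2$ is unramified, the order of $t$ bounds the conductor.

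For the type attached to $E$, write $E^\times/\Q_p^\times=\Delta\times\gamma^{\Z_p}$ with $\Delta$ finite. Let $\theta_t$ be the character which is trivial on $\Delta$ and sends $\gamma$ to $t$. There is a finite Galois-stable set of pairs $(\chi,\theta_0)$, with $\theta_0$ of finite order and $\theta_0|_{\Q_p^\times}=\chi_\p\omega_E$, such that every $\pi$ of this type has central character $\chi$ and parameter $\Ind(\theta_0\theta_t)$ for some pair and some $t\in\mu_{p^\infty}$. For each pair, take the largest quotient of $\T_\chi\widehat\otimes_\OL\Lambda$ on which the pseudocharacter restricts on $G_\p$ to $\tr\Ind(\theta_0\theta_{1+T})$. Let $\I$ be the product of these quotients. It is finite over $\Lambda$ by the first assertion of Proposition~\ref{prop:pan}. Property (a) follows from Proposition~\ref{prop:approx} and Lemma~\ref{lemma:local}.

Embed $E$ in $\OL[1/p]$, and put $u=\gamma/\bar\gamma$, where the bar is the conjugation of $E/\Q_p$. The character $\theta_0\theta_{\zeta u^r}$ agrees with $x\mapsto(x/\bar x)^r$ on an open subgroup of $E^\times$. For $r\geq1$ its induction is therefore irreducible and de Rham with Hodge--Tate weights $\pm r$. Now (b) follows from the second assertion of Proposition~\ref{prop:pan}.
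\end{proof}

\subsection{Exponential Polynomials}
Fix an algebraic closure $\Omega$ of $\Frac\Lambda$ containing $\Qbar_p$. The next lemma is a variant of Stubley's rigidity theorem \cite[\S4]{St}. We deduce it from the following theorem of Monsky \cite{Mo} (see also \cite{Se}). If $G\in\OL[[X_0,\dots,X_s]]$, then the set of $\xi\in\mu_{p^\infty}^{s+1}$ with $G(\xi_0-1,\dots,\xi_s-1)=0$ is a finite union of cosets of subgroups $H\otimes\mu_{p^\infty}$, where $H$ is a direct summand of $\Z_p^{s+1}$.

\begin{lemma}\label{lemma:exponential}
Let $\J\subset\Omega$ be a finite $\Lambda$-algebra, and let $\varphi\in\J$. Let $z_1,z_2,\dots$ be points of $\J$ above elements $t_i\in\mu_{p^\infty}$ whose orders tend to infinity. Suppose that $z_i(\varphi)$ is an algebraic integer in $F(t_i)$ whose house is at most a constant $C$. Then $\varphi$ is a finite sum $\sum_ec_e(1+T)^e$, with $e\in\Z_p$ and $c_e\in\overline{\Z}_p$.
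\end{lemma}

\begin{proof}
Let $t=t_i$ have order $p^n>1$. Since $p$ is unramified in $F$, we can write $z_i(\varphi)=\sum_{0\le b<p^{n-1}}y_bt^b$ with $y_b\in\OL_F[\mu_p]$. Let $\sigma$ be a complex embedding of $F(\mu_p)$. Averaging $|z_i(\varphi)|^2$ over the extensions of $\sigma$ to $F(t)$ gives $\sum_b|\sigma y_b|^2\le C^2$. For a nonzero integer $y_b$, the mean of $|\sigma y_b|^2$ over $\sigma$ is at least one. So at most $C^2$ of the $y_b$ are nonzero, and they lie in a fixed finite set. After passing to a subsequence, we therefore have
$$z_i(\varphi)=\sum_{m=1}^sd_m\,t_i^{\,e_{m,i}},$$
where $s$ and $d_m\in\OL_F\subset\Z_p$ do not depend on $i$, and $e_{m,i}\in\Z$.

Let $g(T,Z)\in\Lambda[Z]$ be the minimal polynomial of $\varphi$. Apply Monsky's theorem to the power series $g(X_0,\sum_md_m(1+X_m))$. Infinitely many of its zeros $\xi^{(i)}=(t_i,t_i^{e_{1,i}},\dots,t_i^{e_{s,i}})$ lie in one coset of a subgroup $H\otimes\mu_{p^\infty}$, and this coset consists of zeros. Raising such a $\xi^{(i)}$ to a fixed power, with $i$ large, gives a nontrivial element of $H\otimes\mu_{p^\infty}$ whose order equals that of its first coordinate. So $H$ contains a vector $(1,e_1,\dots,e_s)$. Hence there are roots of unity $\eta_m$ such that the coset contains $(t,\eta_1t^{e_1},\dots,\eta_st^{e_s})$ for all $t\in\mu_{p^\infty}$.

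Put $\psi=\sum_md_m\eta_m(1+T)^{e_m}$. The power series $g(T,\psi)$ has infinitely many zeros, so it vanishes. Thus $\varphi$ is a conjugate of $\psi$ over $\Frac\Lambda$. These conjugates are obtained by conjugating the constants $\eta_m$.
\end{proof}

\section{Finitely many non-CM forms}

The Main Theorem follows from the next statement, which treats all $\chi$ together.

\begin{theorem}\label{theorem:finite}
All but finitely many elements of $\NN_0$ have complex multiplication.
\end{theorem}

\begin{proof}
Suppose not. Only finitely many elements of $\NN_0$ have conductor below a given bound. So there are non-CM elements $\pi_1,\pi_2,\dots$ of a single type whose conductors tend to infinity. Let $\I$ and $u$ be given by Proposition~\ref{prop:family}, and let $t_i$ be attached to $\pi_i$ as in part (a). The orders of the $t_i$ tend to infinity. We reach a contradiction in five steps.

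\medskip
\emph{Step 1: Sums of Hecke eigenvalues are exponential polynomials.}
Let $\pi_i=\pi_{i,1},\dots,\pi_{i,D}$ be the distinct conjugates of $\pi_i$ over $F(t_i)$. They come from distinct points of $\I$ above $t_i$, so $D$ is at most the number of generators of the $\Lambda$-module $\I$. We may therefore assume that $D$ does not depend on $i$.

Together, the $D$ conjugates give a point $z_i$ of the $D$-fold tensor product $\I\otimes_\Lambda\dots\otimes_\Lambda\I$. This ring has finitely many minimal primes, so we may assume that all the $z_i$ factor through one quotient $\J$ which is a domain. The finite map $\Lambda\to\J$ is injective, because there are infinitely many distinct $t_i$. Embed $\J$ in $\Omega$.

Let $P$ be a polynomial with integer coefficients in variables $X_\q$. Write $P(\pi)$ for its value at the numbers $\lambda_\q(\pi)$. Its value at the elements $\lambda_\q\in\T$ has $D$ images in $\J$, one for each factor. Let $\varphi_P$ be their sum. Then $z_i(\varphi_P)=\sum_mP(\pi_{i,m})$ lies in $F(t_i)$. By \eqref{eq:bounds}, these numbers have bounded house and a common denominator prime to $p$. Lemma~\ref{lemma:exponential} gives
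$$\varphi_P=\sum_{e\in \Sigma_P}c_{P,e}(1+T)^e,$$
with $\Sigma_P\subset\Z_p$ finite and $c_{P,e}\ne0$. We put $c_{P,e}=0$ for other $e$, and write $\Sigma_\q$ for $\Sigma_{X_\q}$.

Let $t=\zeta u^r$, with $r\ge1$ and $\zeta\in\mu_{p^\infty}$. The ring $\overline{\Z}_p\J\subset\Omega$ is integral over $\overline{\Z}_p\otimes_\OL\Lambda$. So evaluation at $1+T=t$ extends to a $\overline{\Z}_p$-algebra map $z_t:\overline{\Z}_p\J\to\Qbar_p$. By Proposition~\ref{prop:family}(b), it gives $\pi_{t,1},\dots,\pi_{t,D}\in\NN_r$, and
\begin{equation}\label{eq:vertical}
\sum_{m=1}^DP(\pi_{t,m})=\sum_{e\in \Sigma_P}c_{P,e}\,\zeta^eu^{er}\qquad\text{for every }P.
\end{equation}

\medskip
\emph{Step 2: The $u^e$ are Weil numbers of weight zero.}
Given $P$, choose $n$ so that the elements of $\Sigma_P\cup-\Sigma_P$ are distinct modulo $p^n$. For $e$ in this set and $r\ge1$, Fourier inversion in \eqref{eq:vertical} gives
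\begin{equation}\label{eq:inversion}
c_{P,e}\,u^{er}=p^{-n}\sum_{\zeta\in\mu_{p^n}}\zeta^{-e}\sum_{m=1}^DP(\pi_{\zeta u^r,m}).
\end{equation}
Taking $r=1,2$ shows that $u^e$ and $c_{P,e}$ are algebraic for $e\in \Sigma_P$. The numbers $P(\pi)$ are real, so complex conjugation exchanges the right sides for $e$ and $-e$. Hence $\Sigma_P=-\Sigma_P$.

Now let $P=X_\q$ and $e\in \Sigma_\q$, and put $b=u^e$ and $c=c_{P,e}$. By \eqref{eq:bounds} and \eqref{eq:inversion}, the house of $cb^r$ is at most $3D\,\Nm\q$, and $p^n(\Nm\q)^{k+2r}cb^r$ is an algebraic integer. Let $r$ tend to infinity. We find that $b$ has house at most one and that $(\Nm\q)^2b$ is an algebraic integer. The same holds for $b^{-1}=u^{-e}$. Therefore
\begin{equation}\label{eq:weil}
\text{every conjugate of $b$ has absolute value one, and $(\Nm\q)^2b^{\pm1}$ are algebraic integers.}
\end{equation}

\medskip
\emph{Step 3: The size of $\Sigma_\q$ is bounded independently of $\q$.}
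The ring $\T\widehat\otimes_\OL\T$ is noetherian. So the ideal generated by all the elements $\lambda_\q\otimes1-1\otimes\lambda_\q$ is generated by those with $\q$ in a finite set $Q$. Two points of $\T$ which agree on $\lambda_\q$ for $\q\in Q$ then agree on every $\lambda_\q$.

Let $L_0$ be the number field generated over $F$ by the $c_{P,e}$ and $u^e$, where $P$ is a monomial of degree at most $D$ in the $X_\q$ with $\q\in Q$, and $e\in \Sigma_P$. Let $\sigma\in\Gal(\Qbar/L_0(\mu_{p^\infty}))$ and $t=\zeta u^r$. For these monomials, \eqref{eq:vertical} gives
$$\sum_mP(\sigma\pi_{t,m})=\sum_mP(\pi_{t,m}).$$
In characteristic zero, a multiset of $D$ vectors is determined by its power sums of degree at most $D$. So the vectors $(\lambda_\q(\sigma\pi_{t,m}))_{\q\in Q}$ are a permutation of the vectors $(\lambda_\q(\pi_{t,m}))_{\q\in Q}$. The $\sigma\pi_{t,m}$ belong to $\NN_r$, so they are points of $\T$. By the choice of $Q$, the same permutation works for all $\q$. Thus $\sigma$ fixes $\sum_m\lambda_\q(\pi_{t,m})$ for every $\q$. By \eqref{eq:inversion}, it fixes $u^e$ for every $\q$ and every $e\in \Sigma_\q$.

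Since $u^e$ also lies in $\OL$, it lies in
$$L=L_0(\mu_{p^\infty})\cap\OL[1/p].$$
This is a number field. Indeed, it is fixed by the absolute Galois group of the $p$-adic field $L_0\cdot\OL[1/p]$, whose image in $\Gal(L_0(\mu_{p^\infty})/L_0)$ is open.

Let $d=[L:\Q]$, and let $b=u^e$ with $e\in \Sigma_\q$. By \eqref{eq:weil}, the fractional ideal $b\OL_L$ is supported on the at most $d$ primes which divide $\Nm\q$, with exponents between $-4d$ and $4d$. By \eqref{eq:weil} and Kronecker's theorem, this ideal determines $b$ up to a root of unity in $L$. As $u$ has infinite order, $b$ determines $e$. Hence
$$\#\Sigma_\q\le N:=\#\mu(L)\cdot(8d+1)^d\qquad\text{for every }\q.$$

\medskip
\emph{Step 4: Infinitely many of the $\pi_{u^r,1}$ have CM.}
For $r\ge1$, let $\rho_{r,m}$ be the Galois representation of $\pi_{u^r,m}$, and put $\Phi_r=\sum_m\tr\ad\rho_{r,m}$. By \eqref{eq:vertical} and Step 3, the sequence $r\mapsto\Phi_r(\Frob_\q)$ is a sum of at most $N$ geometric progressions. So for each $s\ge1$ the identity
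\begin{equation}\label{eq:hankel}
\det\bigl(\Phi_{s+a+b}(g)\bigr)_{0\le a,b\le N}=0
\end{equation}
holds for every $g=\Frob_\q$. By the Chebotarev density theorem, it holds for all $g\in G_F$.

Suppose that none of the $\pi_{u^r,1}$ with $s\le r\le s+2N$ has CM. Let $\mathbf G$ be the Zariski closure of the image of $G_F$ in $\prod_{r,m}\PGL_2$, with $r$ in this range. Its identity component $\mathbf G^\circ$ is reductive, and \eqref{eq:hankel} holds on $\mathbf G$. By Section~\ref{sect:newforms}, $\mathbf G^\circ$ maps onto the factor indexed by $(r,1)$. Let $H_r$ be an almost simple factor of $\mathbf G^\circ$ which maps onto it. Then $H_r$ has type $A_1$.

Suppose $H_r$ maps nontrivially to the factor $(r',m)$. Then it maps onto that factor. The centre and the other almost simple factors of $\mathbf G^\circ$ commute with $H_r$, so they map trivially to both $(r,1)$ and $(r',m)$. The two projections of $\mathbf G^\circ$ therefore differ by an automorphism of $\PGL_2$, which is inner. So $\ad\rho_{r,1}$ and $\ad\rho_{r',m}$ are isomorphic on an open subgroup of $G_F$. Their Hodge--Tate weights at $\p$ are $\{0,\pm2r\}$ and $\{0,\pm2r'\}$, and hence $r'=r$.

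It follows that for $g=\prod_rh_r$, with $h_r\in H_r$, we have
$$\Phi_r(g)=n_r\tr\ad(h_r)+3(D-n_r)$$
for some integers $n_r\ge1$. The values $\Phi_s(g),\dots,\Phi_{s+2N}(g)$ can thus be prescribed arbitrarily, which contradicts \eqref{eq:hankel}. So among any $2N+1$ consecutive values of $r$, there is one for which $\pi_{u^r,1}$ has CM.

\medskip
\emph{Step 5: Conclusion.}
By Step 4, infinitely many $\pi_{u^r,1}$ have CM by the same character $\epsilon$. Let $\epsilon(\q)=-1$, and let $x\in\J$ be the image of $\lambda_\q+1$ under the first factor. By \eqref{eq:cm}, $z_{u^r}(x)=0$ for infinitely many $r$. A nonzero element of $\J$ divides a nonzero element of $\Lambda$, and the latter has only finitely many zeros. So $x=0$. Evaluating at $z_i$ gives $\lambda_\q(\pi_i)=-1$ whenever $\epsilon(\q)=-1$. By \eqref{eq:cm}, $\pi_i$ has CM, contrary to our choice.
\end{proof}

\begin{remark}
The fixed field $L$ in Step 3 cannot be replaced by a bound on degrees over $\Q(\mu_{p^\infty})$. For a rational prime $q$ and $\zeta\in\mu_{p^\infty}$, the roots of $X^2-(\zeta+\zeta^{-1})X+q$ are Weil $q$-numbers of degree at most two over $\Q(\mu_{p^\infty})$. They fall into infinitely many classes modulo roots of unity. Indeed, all their conjugates have real part in $[-1,1]$, and this fails for a fixed Weil $q$-number times a root of unity of large order.
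\end{remark}

\begin{remark}
The proof is not effective. It does not treat an inert prime, several primes with unbounded exponents, or varying $k$. It shows that all but finitely many newforms in the tower are motivic and satisfy the Ramanujan conjecture, since CM forms have these properties. For the remaining forms, including those of \cite{MS}, it leaves both questions open.
\end{remark}

\end{document}
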